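\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\supp}{\operatorname{supp}}
\renewcommand{\dim}{\operatorname{dim}_H}
\title[Local dimension for complex H\'enon maps]{Multifractal analysis of Green currents for complex H\'enon maps}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
We determine the local dimension spectrum of the Green current of an arbitrary complex H\'enon map, and of each of its non-zero slices by a holomorphic curve. No hyperbolicity is assumed and the Jacobian is unrestricted. The spectrum is described by hyperbolic measures, by horseshoes and by a Legendre transform. We also prove that, from zero up to the first zero of the unstable pressure, the geometric potentials have unique equilibrium states and the pressure is $C^1$.
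\end{abstract}
\maketitle

For a uniformly hyperbolic conformal system, the local dimension spectrum of a Gibbs measure is the Legendre transform of a function defined by pressure, see \cite{P}. Without uniform hyperbolicity, complete descriptions have mostly been confined to dimension one. Jordan and Rams \cite{JR} gave one for weak Gibbs measures of Markov interval maps with parabolic points, including the points of infinite local dimension. For rational maps, Gelfert, Przytycki and Rams \cite{GPR} studied the Lyapunov spectrum. Przytycki and Rivera-Letelier \cite{PRL} described the local dimension spectrum of the measure of maximal entropy under a weak hyperbolicity assumption; see also \cite{MS}.

In two complex variables, the harmonic measure of a polynomial Julia set is replaced by the slices of the Green current of a H\'enon map. Bedford, Lyubich and Smillie \cite{BLS} showed that the slices by unstable manifolds give the conditional measures of the measure of maximal entropy. This determines their local dimension at typical points. For hyperbolic H\'enon maps the classical theory applies, and the dimension of the Julia sets was computed by Verjovsky and Wu \cite{VW}. For maps with tangencies, the closest results we know are those of Takahasi \cite{T1,T2}. They concern the Lyapunov and Birkhoff spectra of real, strongly dissipative H\'enon-like maps at the first bifurcation parameter.

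Our goal is a description as complete as the one in \cite{JR}, valid for every complex H\'enon map. Persistent tangencies, infinitely many sinks and neutral cycles are all allowed. There is then no Markov partition and no finite set of critical orbits, and the local dimension at a point need not be given by its Lyapunov exponent.

We replace cylinders by discs cut out by the Green function, using the normalisation of Bedford and Smillie \cite{BS8}. The principle that stretches of orbit lost in a near tangency carry no entropy comes from work on real surfaces by Buzzi, Crovisier and Sarig \cite{BCS2} and by Burguet \cite{Bu}. Here it follows from counting zeros of holomorphic functions. The remaining stretches are closed up into horseshoes, in the spirit of Katok \cite{K}. They need not be recurrent, so we use the two Green functions to connect both of their ends to a saddle. The lower bounds use the concatenation method of \cite{GR} and \cite{JR}.

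\section{Notation and results}

A \emph{complex H\'enon map} is a finite composition of maps $(z,w)\mapsto(\pi(z)-aw,z)$, where $a\neq0$ and $\pi$ is a polynomial of degree at least two. Every polynomial automorphism of $\C^2$ with positive entropy is conjugate to such a map \cite{FM}. Fix a complex H\'enon map $f$. Let $d\geq2$ be its degree and $b$ its Jacobian, which is constant. The Green functions
\[
G^\pm(x)=\lim_{n\to\infty}d^{-n}\log^+|f^{\pm n}(x)|
\]
are continuous and plurisubharmonic, and $G^\pm\circ f=d^{\pm1}G^\pm$. The set $K^\pm=\{G^\pm=0\}$ consists of the points with bounded forward, respectively backward, orbit. The Green current $T^\pm=dd^cG^\pm$ has support $J^\pm=\partial K^\pm$. See \cite{BS1} for these facts.

The local dimension of a measure $\nu$ at $x$ is
\[
d_\nu(x)=\lim_{r\to0}\frac{\log\nu(B(x,r))}{\log r},
\]
if the limit exists. We consider the trace measure $\tau=T^+\wedge dd^c|x|^2$ and, for a holomorphic immersion $\gamma$ of the unit disc $\D$ into $\C^2$, the slice $\nu_\gamma=dd^c(G^+\circ\gamma)$. Since $\nu_{f\circ\gamma}=d\,\nu_\gamma$, the slices play the part of a conformal measure for the potential $-\log d$. For $\alpha\in(0,\infty]$ put
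\[
X_\alpha(\gamma)=\{\zeta\in\supp\nu_\gamma:d_{\nu_\gamma}(\zeta)=\alpha\},\qquad
X_\alpha=\{x\in J^+:d_\tau(x)=2+\alpha\}.
\]
By Lemma \ref{scales} below, $X_\alpha$ is also the set of points where $G^+$ vanishes to order exactly $\alpha$.

Let $\M$ be the set of ergodic invariant probability measures with one positive and one negative Lyapunov exponent. It contains every ergodic measure of positive entropy. For $\mu\in\M$ let $h(\mu)$ be the entropy and $\lambda(\mu)$ the positive exponent. The other exponent is $\log|b|-\lambda(\mu)$, and $h(\mu)\leq\min(\log d,2\lambda(\mu))$. Let $\cS$ be the closure of $\{(\lambda(\mu),h(\mu)):\mu\in\M\}$. We will see that $\cS$ is compact and convex. Let $[\chi_{\inf},\chi_{\sup}]$ be its projection to the first coordinate, and put
\[
\alpha_{\min}=\frac{\log d}{\chi_{\sup}},\qquad
\alpha_{\max}=\frac{\log d}{\chi_{\inf}}\in(0,\infty],\qquad
\delta=\sup_{\mu\in\M}\frac{h(\mu)}{\lambda(\mu)}.
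\]
Finally, define
\[
H(\chi)=\max\{h:(\chi,h)\in\cS\},\qquad
F(\alpha)=\frac{H(\chi)}{\chi}\quad\text{where }\chi=\frac{\log d}{\alpha}.
\]

\begin{theorem}\label{main}
Let $f$ be a complex H\'enon map and let $\gamma:\D\to\C^2$ be a holomorphic immersion with $\nu_\gamma\neq0$.
\begin{enumerate}
\item For every finite $\alpha\in[\alpha_{\min},\alpha_{\max}]$,
\[
\dim X_\alpha(\gamma)=F(\alpha)\qquad\text{and}\qquad\dim X_\alpha=2+F(\alpha).
\]
\item For every other $\alpha\in(0,\infty)$, $\dim X_\alpha(\gamma)=0$ and $\dim X_\alpha\leq2$.
\item $\dim(\supp\nu_\gamma\setminus X_\infty(\gamma))=\delta$ and $\dim(J^+\setminus X_\infty)=2+\delta$.
\item If $\alpha_{\max}=\infty$ then $F$ is nondecreasing, and
\[
\dim X_\infty(\gamma)=\dim\supp\nu_\gamma,\qquad\dim X_\infty=\dim J^+.
\]
\end{enumerate}
\end{theorem}

In the interior of its domain the spectrum is seen by uniformly hyperbolic sets. By a \emph{horseshoe} we mean a totally disconnected, transitive, locally maximal hyperbolic set of saddle type.

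\begin{theorem}\label{horse}
For $\alpha\in(\alpha_{\min},\alpha_{\max})$, the number $F(\alpha)$ is the supremum of $h(\mu)/\lambda(\mu)$ over the ergodic measures $\mu$ which are supported on a horseshoe and satisfy $\lambda(\mu)=(\log d)/\alpha$.
\end{theorem}

Define the unstable pressure $P$ and the function $\beta$ by
\[
P(t)=\sup_{\mu\in\M}\{h(\mu)-t\lambda(\mu)\},\qquad
\beta(q)=\sup_{\mu\in\M}\frac{h(\mu)-q\log d}{\lambda(\mu)}.
\]
Then $\delta$ is the first zero of $P$, and $P(\beta(q))=q\log d$ whenever $\beta(q)$ is finite.

\begin{theorem}\label{legendre}
\begin{enumerate}
\item[]
\item On $[\alpha_{\min},\alpha_{\max}]\setminus\{\infty\}$ the function $F$ is concave and continuous, and $F(\alpha)=\inf_{q\in\R}\{\beta(q)+q\alpha\}$.
\item For every positive $\chi\in[\chi_{\inf},\chi_{\sup}]$,
\[
\dim\Big\{x\in K^+:\lim_{n\to\infty}\tfrac1n\log\|Df^n(x)\|=\chi\Big\}
=2+\frac1\chi\inf_{t\in\R}\{P(t)+t\chi\}.
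\]
\end{enumerate}
\end{theorem}

The function $\lambda$ is only upper semicontinuous, so for $t>0$ compactness alone does not produce equilibrium states. Our covering estimates do.

\begin{theorem}\label{equil}
For every $t\in[0,\delta)$ there is a unique $\mu_t\in\M$ with $h(\mu_t)-t\lambda(\mu_t)=P(t)$. The function $P$ is $C^1$ on $[0,\delta)$, with $P'(t)=-\lambda(\mu_t)$. For $\alpha=(\log d)/\lambda(\mu_t)$ we have $F(\alpha)=h(\mu_t)/\lambda(\mu_t)$.
\end{theorem}

We make a few comments. The spectrum of a slice does not depend on the curve, which may be a line, a piece of an unstable manifold, or any other disc charged by $T^+$. Applying the theorems to $f^{-1}$ gives the spectrum of $T^-$. Part 4 of Theorem \ref{main} is the counterpart of the result on infinite local dimension in \cite{JR}. Its hypothesis can hold only if $|b|\leq1$. We do not prove that the spectrum is real analytic, and we do not treat the local dimension of the measure $T^+\wedge T^-$ in $\C^2$.

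Section 2 expresses local dimension through the size of certain discs. Section 3 bounds the number of these discs by the entropy of hyperbolic measures, which is the main step. Theorem \ref{main} is proved in section 4, Theorems \ref{horse} and \ref{legendre} in section 5, and Theorem \ref{equil} in section 6.

\section{The Green function and local dimension}

We use three known facts.
\begin{itemize}
\item[(A)] The sets $\Omega_R=\{G^+\leq R,\ G^-\leq R\}$ are compact \cite{BS1}.
\item[(B)] Saddle periodic points exist. If $p$ is one of them and $\sigma:\D\to\C^2$ is holomorphic with $G^+\circ\sigma$ not harmonic, then $\sigma$ has a transverse intersection with $W^s(p)$. The same holds for $G^-$ and $W^u(p)$. See \cite[Section 9]{BLS} and \cite[Lemma 5.1]{DL}.
\item[(C)] For $\mu\in\M$ and $\varepsilon>0$ there is a horseshoe, possibly a single periodic orbit, carrying an ergodic measure whose entropy and positive exponent are within $\varepsilon$ of $h(\mu)$ and $\lambda(\mu)$. See \cite{K} and \cite{ACW}.
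\end{itemize}
By (B), all saddles are homoclinically related. Hence finitely many horseshoes always lie in a common one. On a horseshoe, $\lambda$ is the integral of a H\"older function, and every invariant measure is approximated, weakly and in entropy, by ergodic ones. With (C) this shows that $\cS$ is convex. It is compact because all invariant measures live on $\Omega_0$.

Passing to an iterate multiplies $h$, $\lambda$ and $\log d$ by the same integer and does not change $G^\pm$. So we assume that $f$ has a saddle fixed point $p$. We fix exhaustions $W^s_j$ and $W^u_j$ of $W^s(p)$ and $W^u(p)$ by compact discs.

Let $\cD$ be the compact family of holomorphic maps $\D\to\Omega_1$. For a holomorphic map $\sigma:\D\to\C^2$ and $\zeta\in\D$, let $\rho_k(\zeta)$ be the distance from $\zeta$ to the set $\{G^+\circ\sigma\geq d^{-k}\}\cup\partial\D$. This is a $1$-Lipschitz function of $\zeta$. We write
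\begin{gather*}
g_k=-\log\rho_k(\zeta),\qquad\psi_k=\log|(f^k\circ\sigma)'(\zeta)|,\qquad D_k=g_k-\psi_k,\\
\sigma_{\zeta,k}(w)=f^k\circ\sigma(\zeta+\rho_k(\zeta)w).
\end{gather*}
Suppose that $\sigma(\D)\subset\Omega_2$ and $\rho_k(\zeta)>0$. Then $\sigma_{\zeta,k}$ takes values in $\Omega_2$, and belongs to $\cD$ if $k\geq1$. Cauchy's estimates give
\begin{equation}\label{cauchy}
|(f^k\circ\sigma)'|\leq C\rho_k(\zeta)^{-1},\quad|(f^k\circ\sigma)''|\leq C\rho_k(\zeta)^{-2}\quad\text{on }B(\zeta,\rho_k(\zeta)/2).
\end{equation}
Together with the uniform continuity of $G^+$ on $\Omega_2$, this provides an integer $A$, depending only on $f$, such that if $G^+(\sigma(\zeta))=0$ and $\sigma'(\zeta)\neq0$ then
\begin{equation}\label{lip}
0\leq g_{k+1}-g_k\leq A,\qquad|\psi_{k+1}-\psi_k|\leq A,\qquad D_k\geq-A.
\end{equation}
A large value of $D_k$ means that the derivative at $\zeta$ is much smaller than the size of the disc suggests, as happens near a tangency.

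For $x\in K^+$ we also let $R_k(x)$ be the distance from $x$ to $\{G^+\geq d^{-k}\}$.

\begin{lemma}\label{scales}
Let $\alpha\in(0,\infty]$ and $\chi=(\log d)/\alpha$. A point $\zeta\in\supp\nu_\gamma$ belongs to $X_\alpha(\gamma)$ if and only if $g_k/k\to\chi$. A point $x\in J^+$ belongs to $X_\alpha$ if and only if $-\frac1k\log R_k(x)\to\chi$.
\end{lemma}
\begin{proof}
In the first case let $n(r)=\nu_\gamma(B(\zeta,r))$ and let $M(r)$ be the supremum of $G^+\circ\gamma$ on $B(\zeta,r)$. In the second let $n(r)=r^{-2}\tau(B(x,r))$ and let $M(r)$ be the supremum of $G^+$ on $B(x,r)$. In both cases $n$ is nondecreasing, and the function is non-negative and vanishes at the centre. The formulas of Jensen and Poisson give
\[
n(r/2)\leq CM(r),\qquad M(r/2)\leq C\int_0^rn(s)\,\frac{ds}s.
\]
Splitting the integral at $r^2$, we see that $\log n(r)/\log r\to\alpha$ if and only if $\log M(r)/\log r\to\alpha$. For large $k$ we have $M(\rho_k)=d^{-k}$, respectively $M(R_k)=d^{-k}$. The lemma follows since $M$ is monotone.
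\end{proof}

Call $\sigma\in\cD$ \emph{$c$-wide} if $\max_{|w|\leq1/2}G^+(\sigma(w))\geq c$ and $G^+(\sigma(0))\leq c/4$.

\begin{lemma}\label{wide}
For every $c>0$ there is an integer $j$ such that each $c$-wide $\sigma$ has the following properties.
\begin{enumerate}
\item It meets $W^s_j$ transversely at some point, at an angle at least $1/j$.
\item For $s>0$, the set $\{|w|\leq1/4:|\sigma'(w)|\leq s\}$ is covered by $j$ discs of radius $js^{1/j}$.
\end{enumerate}
\end{lemma}
\begin{proof}
The $c$-wide discs form a compact family, so it is enough to find $j$ in a neighbourhood of each of them. By Harnack's inequality $G^+\circ\sigma$ is not harmonic. Part 1 then follows from (B), as transverse intersections persist. For part 2, take a coordinate of $\sigma'$ which is not identically zero, and a circle $|w|=r\in(1/4,1/2)$ on which it does not vanish. For all nearby discs this coordinate has the same number of zeros $w_i$ inside the circle. Its modulus on $|w|\leq1/4$ is at least a fixed multiple of $\prod|w-w_i|$.
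\end{proof}

From now on a number $\eta>0$ is chosen first, then $\kappa>0$ small in terms of $\eta$, and then $m$ large in terms of both. Constants implied by $O(\cdot)$ may depend on $f$, on $\eta$ and on the constants implied in the hypotheses. They never depend on $\kappa$, $m$, $\chi$ or the disc.

Wide discs appear whenever $g_k$ grows. Let $l=\lceil1/\eta\rceil$. If $\rho_{k+l}<\rho_k/2$, $k\geq1$ and $G^+(f^k\sigma(\zeta))\leq d^{-l}/4$, then $\sigma_{\zeta,k}$ is $d^{-l}$-wide. Since $l\eta\geq1>\log2$, we obtain the following statement.
\begin{itemize}
\item[(W)] Suppose that $g_k=\chi k+O(\kappa m)$ with $\chi\geq\eta$ on an interval of times on which $G^+(f^k\sigma(\zeta))\leq d^{-l}/4$. Then, for a suitable constant $C$, every subinterval of length $C\kappa m$ contains a time $k$ for which $\sigma_{\zeta,k}$ is $d^{-l}$-wide.
\end{itemize}
We fix $j$ as in Lemma \ref{wide} for $c=d^{-l}$, valid for both $f$ and $f^{-1}$. It depends only on $\eta$.

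Let $x\in\C^2$, $v\in\C^2$ and $x_k=f^k(x)$. We call $(x,v)$ \emph{regular}, of length $m$ and exponent $\chi$, if
\[
x_k\in\Omega_2\quad\text{and}\quad\log|Df^k(x)v|=\chi k+O(\kappa m)\qquad\text{for }0\leq k\leq m.
\]
We always write $\chi'=\log|b|-\chi$.

\begin{lemma}\label{linear}
Let $(x,v)$ be regular. For $0\leq i\leq k\leq m$,
\begin{align*}
\log\|Df^{k-i}(x_i)\|&\leq\max(\chi,\chi')(k-i)+O(\kappa m),\\
\log\|Df^{i-k}(x_k)\|&\leq-\min(\chi,\chi')(k-i)+O(\kappa m).
\end{align*}
Suppose that $s\geq0$ and $Q\geq e^{\kappa m}$ satisfy $\|Df^{k-i}(x_i)\|\leq Qe^{s(k-i)}$ for all such $i,k$. If $k\leq m$ and $|y-x|\leq Q^{-3}e^{-sk}$, then
\[
|f^i(y)-x_i|\leq2Qe^{si}|y-x|\qquad\text{for }0\leq i\leq k.
\]
The same statement holds for $f^{-1}$, starting from $x_m$.
\end{lemma}
\begin{proof}
Use unitary frames whose first vector is parallel to $Df^k(x)v$. The matrices of $Df(x_k)$ are then bounded and upper triangular. The products of their diagonal entries from time $i$ to time $k$ have moduli $e^{\chi(k-i)+O(\kappa m)}$ and $e^{\chi'(k-i)+O(\kappa m)}$. The off-diagonal entry of the product is a sum of at most $m$ terms, each a bounded multiple of a product of the first kind times one of the second kind. This gives the first estimate. The second follows from $\|L^{-1}\|=\|L\|/|\det L|$ for $2\times2$ matrices.

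For the last assertion let $\xi_i=f^i(y)-x_i$, so that $\xi_{i+1}=Df(x_i)\xi_i+O(|\xi_i|^2)$. If the bound holds before time $i$, then
\[
|\xi_i|\leq Qe^{si}|\xi_0|+C\sum_{t<i}Qe^{s(i-t)}\cdot4Q^2e^{2st}|\xi_0|^2\leq Qe^{si}|\xi_0|(1+4Cm/Q).
\]
So it holds at time $i$ as well.
\end{proof}

\begin{lemma}\label{lyap}
Let $x=\gamma(\zeta)\in K^+$ and suppose that $\psi_k/k\to\chi$, where $\chi\geq\max(\chi',0)$. Then $g_k/k$, $-\frac1k\log R_k(x)$ and $\frac1k\log\|Df^k(x)\|$ all converge to $\chi$.
\end{lemma}
\begin{proof}
After applying an iterate of $f$ and shrinking the disc, we may assume that $\gamma\in\cD$. For each $\kappa$, the pair $(x,\gamma'(\zeta))$ is regular of every large length $m$. Lemma \ref{linear} gives the limit of the norms. It also shows that $f^m$ maps a ball of radius $e^{-\chi m-O(\kappa m)}$ about $x$ so close to $x_m$ that $G^+<1$ on the image. Hence
\[
\psi_m-A\leq g_m\leq-\log R_m(x)+O(1)\leq\chi m+O(\kappa m).\qedhere
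\]
\end{proof}

\section{Covers of $X_\alpha$ and hyperbolic measures}

Put
\[
H_\eta(\chi)=\sup\{h(\mu):\mu\in\M,\ |\lambda(\mu)-\chi|\leq\eta\},
\]
with $\sup\emptyset=0$. As $\eta\to0$, this tends to $H(\chi)$ for $\chi\in[\chi_{\inf},\chi_{\sup}]$ and to $0$ for other $\chi$. We first bound the number of regular orbit segments by $H_\eta$. The next lemma connects the end of such a segment to $p$.

\begin{lemma}\label{hit}
Let $\sigma:\D\to\Omega_2$ be holomorphic and $x=\sigma(0)$. Suppose that $(x,\sigma'(0))$ is regular of length $m$ and exponent $\chi\geq\eta$, with $\chi'\leq0$. Then there are $m_1\leq m$, with $m_1=m-O(\kappa m)$, and a point $z=\sigma(\zeta)$ such that
\begin{enumerate}
\item $f^{m_1}(z)\in\Omega_1$, and $f^{m_1}\circ\sigma$ meets $W^s_j$ there at an angle at least $1/j$;
\item $(z,\sigma'(\zeta))$ is regular of length $m_1$ and exponent $\chi$;
\item $|f^k(z)-x_k|\leq e^{-\chi(m-k)+O(\kappa m)}$ for $0\leq k\leq m_1$.
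\end{enumerate}
\end{lemma}
\begin{proof}
We have $G^+(x_k)\leq2d^{k-m}$, which is at most $1/2$ for $k\leq m-2$. For these $k$, Lemma \ref{linear} gives $\rho_k(0)\geq e^{-\chi k-O(\kappa m)}$, and \eqref{cauchy} gives the opposite bound. So $g_k=\chi k+O(\kappa m)$. By (W) there is $m_1=m-O(\kappa m)$ such that $\sigma_{0,m_1}$ is $d^{-l}$-wide. Lemma \ref{wide} provides $\zeta$ with $|\zeta|<\rho_{m_1}(0)$ satisfying part 1. Part 3 is the Schwarz lemma for $\sigma_{0,k}$.

If $k\leq m_1-C\kappa m$ with $C$ large, then \eqref{cauchy} gives
\[
|(f^k\circ\sigma)'(\zeta)-(f^k\circ\sigma)'(0)|\leq e^{\chi k-\chi(m_1-k)+O(\kappa m)}\leq\tfrac12|(f^k\circ\sigma)'(0)|.
\]
The orbit of $z$ stays in $\Omega_2$ up to time $m_1$, so the remaining $O(\kappa m)$ steps change the derivative by a factor $e^{O(\kappa m)}$. This proves part 2.
\end{proof}

\begin{lemma}\label{closing}
Let $\chi\in[\eta,A]$, and let $Z$ be a non-empty finite set of regular pairs of length $m$ and exponent $\chi$. Suppose that for any two distinct pairs in $Z$, with base points $x$ and $\tilde x$, there is $k\in[\sqrt\kappa\,m,(1-\sqrt\kappa)m]$ such that $|x_k-\tilde x_k|\geq e^{-O(\kappa m)}$. Then
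\[
\log\#Z\leq m(H_\eta(\chi)+5\eta).
\]
\end{lemma}
\begin{proof}
Suppose first that $\chi'>-\eta$. Apply Lemma \ref{linear} to $f^{-1}$ with $s=\eta$ and $Q=e^{O(\kappa m)}$ so large that $2Q^{-2}$ is less than the given separation. It shows that the end points $x_m$ are $Q^{-3}e^{-\eta m}$-separated. They lie in a compact subset of $\R^4$, so $\#Z\leq e^{5\eta m}$. From now on $\chi'\leq-\eta$.

\emph{Step 1: homoclinic orbits.} Let $(x,v)\in Z$. Apply Lemma \ref{hit} to a straight disc of fixed small radius through $x$ in the direction $v$. We obtain $z$ and $m_1$, with $w=f^{m_1}(z)\in W^s_j$. Let $\tilde\sigma:\D\to W^s(p)\cap\Omega_2$ be a disc centred at $w$ whose size depends only on $j$.

In the triangular frames along the orbit of $z$, the second component of $\tilde\sigma'(0)$ is bounded below, because of the angle. Hence $|Df^{-k}(w)\tilde\sigma'(0)|\geq e^{-\chi'k-O(\kappa m)}$ for $k\leq m_1$. Lemma \ref{linear} gives the matching upper bound. So $(w,\tilde\sigma'(0))$ is regular for $f^{-1}$, with exponent $-\chi'\geq\eta$, and we can apply Lemma \ref{hit} to $f^{-1}$ and $\tilde\sigma$.

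The result is a homoclinic orbit $(q_k)_{k\in\Z}$ and a time $m_0=O(\kappa m)$ with the following properties. The point $q_{m_1}$ lies on $\tilde\sigma$. The point $q_{m_0}$ lies in $W^u_j$, and $W^s(p)$ meets $W^u_j$ there at an angle at least $1/j$. Between these times, the tangent vector to $W^s(p)$ changes its length at the rate $\chi'$, up to factors $e^{O(\kappa m)}$. Finally,
\begin{equation}\label{near}
|q_k-x_k|\leq e^{-\eta\min(k,m-k)+O(\kappa m)}\qquad\text{for }m_0\leq k\leq m_1.
\end{equation}

Choose unitary frames along $(q_k)$ with first vector tangent to $W^s(p)$. Then $Df(q_k)$ is upper triangular, with diagonal entries $a_k'$ and $a_k$, where $|a_ka_k'|=|b|$. The pair $(p,E^s_p)$ is a hyperbolic fixed point of the map induced by $f$ on tangent lines. Our pairs $(q_k,T_{q_k}W^s(p))$ lie in a fixed compact part of its stable manifold at time $m_1$. By the angle condition, they lie in a fixed compact part of its unstable manifold at time $m_0$. So they converge to $(p,E^s_p)$ at a uniform exponential rate in both directions.

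It follows that there are $c>0$, depending only on $f$ and $\eta$, and $Q=e^{O(\kappa m)}\geq e^{\kappa m}$ such that
\begin{equation}\label{prod}
\prod_{i\leq t<k}|a_t'|\leq Qe^{-2c(k-i)},\qquad\prod_{i\leq t<k}|a_t|\geq Q^{-1}e^{2c(k-i)}
\end{equation}
for all integers $i<k$. By \eqref{near}, and since $\kappa$ is small, we can enlarge $Q$ so that the orbits obtained from distinct elements of $Z$ are at distance at least $Q^{-1}$ at some time in $[0,m]$.

Choose $n_0=O(\kappa m)$ such that, at the times $-n_0$ and $m+n_0$, all these orbits and their tangent lines are within $Q^{-20}$ of $(p,E^s_p)$. Put $\ell=m+2n_0$. We call $(q_k)_{-n_0\leq k<m+n_0}$ a \emph{loop}. Along a loop,
\begin{equation}\label{mean}
\frac1\ell\sum\log|a_t'|=\chi'+O(\kappa).
\end{equation}

\emph{Step 2: shadowing.} Given $\omega\in Z^{\Z}$, concatenate the corresponding loops into a sequence $(y_t)_{t\in\Z}$. In the chosen frames the maps $\Phi_t(\xi)=f(y_t+\xi)-y_{t+1}$ have uniformly bounded second derivatives near $0$, and
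\[
\Phi_t(0)=O(Q^{-20}),\qquad D\Phi_t(0)=B_t+O(Q^{-20}).
\]
Here $B_t$ is upper triangular and its diagonal entries have the same moduli as in the loops. We keep the notation $a_t',a_t$ for them. Since $\kappa$ is small, $Q\leq e^{c\ell}$. So by \eqref{prod}, the products over a complete loop are at most $e^{-c\ell}$ and at least $e^{c\ell}$, respectively. An interval of times contains at most two incomplete loops. Thus \eqref{prod} holds along $(y_t)$ with $Q^2$ in place of $Q$ and $c$ in place of $2c$.

Consequently the operator $(\xi_t)\mapsto(\xi_{t+1}-B_t\xi_t)$ on bounded sequences has an inverse of norm $O(Q^4)$. Indeed, one solves for the second coordinate by summing over the future, and then for the first by summing over the past. On the ball of radius $Q^{-5}$, the maps $\Phi_t-B_t$ have Lipschitz constant $O(Q^{-5})$. By the contraction principle, the equations $\xi_{t+1}=\Phi_t(\xi_t)$ have a unique solution in this ball, and it satisfies $|\xi_t|\leq Q^{-15}$.

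Let $\Pi(\omega)=y_0+\xi_0$. By uniqueness, $\Pi$ is continuous and intertwines the shift with $f^\ell$. It is injective because distinct loops are $Q^{-1}$-separated. Push the uniform Bernoulli measure forward by $\Pi$ and average it over $\ell$ iterates. This gives an ergodic measure $\mu$ with $h(\mu)=\ell^{-1}\log\#Z$.

\emph{Step 3: exponents.} We have $D\Phi_t(\xi_t)=B_t+O(Q^{-15})$. This matrix maps the line through $(1,s)$ to the line through $(1,(a_t/a_t')s+r_t(s))$. Here $r_t(0)=O(Q^{-15})$, and $r_t$ has Lipschitz constant $O(Q^{-5})$ on $|s|\leq Q^{-5}$. The operator $(s_t)\mapsto(s_{t+1}-(a_t/a_t')s_t)$ also has an inverse of norm $O(Q^4)$. The contraction principle therefore gives an invariant sequence of lines with $|s_t|\leq Q^{-10}$. Along these lines, lengths are multiplied by $|a_t'|(1+O(Q^{-10}))$.

By \eqref{mean}, one exponent of $\mu$ is $\chi'+O(\kappa)$, so the other is $\chi+O(\kappa)$. Thus $\mu\in\M$ and $|\lambda(\mu)-\chi|\leq\eta$. Since $h(\mu)\leq\log d$, we get $\log\#Z=\ell h(\mu)\leq mH_\eta(\chi)+O(\kappa m)$.
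\end{proof}

We now turn to covers. For $\sigma\in\cD$ let
\[
E(\sigma)=\{\zeta:|\zeta|\leq1/4,\ G^+(\sigma(\zeta))=0,\ \sigma'(\zeta)\neq0\}.
\]
Call $\zeta\in E(\sigma)$ \emph{shallow} if $D_k\leq2\kappa m$ for all $k\leq m$, and \emph{deep} if $D_k\geq m/(2\kappa)$ for all $k\leq m$.

\begin{lemma}\label{window}
Let $\sigma\in\cD$ and $\chi\in[0,A]$. Consider the points of $E(\sigma)$ with $|g_k-\chi k|\leq2\kappa m$ for all $k\leq m$. The deep ones are covered by $e^{3\eta m}$ discs of radius $e^{-\chi m}$. The deep and the shallow ones together are covered by $e^{m(H_\eta(\chi)+6\eta)}$ such discs.
\end{lemma}
\begin{proof}
If $\chi<\eta$, then $e^{3\eta m}$ discs cover all of $\D$. So let $\chi\geq\eta$.

Consider first the deep points. By (W), each has a time $k=O(\kappa m)$ at which $\sigma_{\zeta,k}$ is $d^{-l}$-wide, and $\rho_k(\zeta)\geq e^{-O(\kappa m)}$. The points with a given $k$ are covered by $e^{O(\kappa m)}$ discs $B(\zeta_0,\rho_k(\zeta_0)/4)$ with $\sigma_{\zeta_0,k}$ wide. A deep point $\zeta=\zeta_0+\rho_k(\zeta_0)w$ in such a disc satisfies
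\[
|\sigma_{\zeta_0,k}'(w)|\leq2e^{-D_k(\zeta)}\leq2e^{-m/(2\kappa)}.
\]
By part 2 of Lemma \ref{wide}, and since $\kappa$ is small, these points lie in $j$ discs of radius $e^{-Am}$. So $e^{O(\kappa m)}$ discs are enough.

If $\zeta$ is shallow then $\psi_k=\chi k+O(\kappa m)$, so $(\sigma(\zeta),\sigma'(\zeta))$ is regular. Suppose that
\[
e^{-\chi(1-2\sqrt\kappa)m}\leq|\zeta-\tilde\zeta|\leq e^{-2\chi\sqrt\kappa\,m}.
\]
Choose $k$ with $-\log|\zeta-\tilde\zeta|\in[\chi k+9\kappa m,\chi k+9\kappa m+A]$. Then $k\in[\sqrt\kappa\,m,(1-\sqrt\kappa)m]$. We have $\rho_k(\zeta)\geq e^{-\chi k-2\kappa m}$ and $\psi_k\geq\chi k-4\kappa m$. By \eqref{cauchy} the linear term in Taylor's formula dominates, and
\[
|f^k\sigma(\zeta)-f^k\sigma(\tilde\zeta)|\geq\tfrac12e^{\psi_k}|\zeta-\tilde\zeta|\geq e^{-14\kappa m}.
\]
Divide $\D$ into $e^{O(\sqrt\kappa\,m)}$ pieces of diameter $e^{-2\chi\sqrt\kappa\,m}$. In each piece take a maximal $e^{-\chi(1-2\sqrt\kappa)m}$-separated set of shallow points. Lemma \ref{closing} bounds its cardinality. Passing to discs of radius $e^{-\chi m}$ costs another factor $e^{O(\sqrt\kappa\,m)}$.
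\end{proof}

A general orbit is neither shallow nor deep. However, it can be cut into pieces most of which are one or the other.

\begin{lemma}\label{select}
Given $L\geq1$ and $\kappa\in(0,1)$, there is an integer $R$ with the following property. If $g,D:[0,1]\to\R$ are $L$-Lipschitz, then there is $i\leq R$ such that all but a proportion $2\kappa$ of the dyadic intervals $I$ of length $2^{-i}$ satisfy both of these conditions:
\begin{enumerate}
\item on $I$, the function $g$ is within $\kappa|I|$ of the affine function with the same values at the end points;
\item either $D\leq\kappa|I|$ on $I$, or $D\geq|I|/\kappa$ on $I$.
\end{enumerate}
\end{lemma}
\begin{proof}
Fix an integer $s$ with $2^s\geq4(L+1/\kappa)/\kappa$, and consider only levels $i$ divisible by $s$. Let $g^{(i)}$ be the piecewise affine interpolation of $g$ at level $i$, and let $\varphi_i$ be the derivative of $g^{(i+s)}-g^{(i)}$. The functions $\varphi_i$ are orthogonal, so $\sum\|\varphi_i\|_2^2\leq L^2$. On $I$ we have $|g-g^{(i+s)}|\leq\kappa|I|/2$. So if the first condition fails on $I$, the mean of $\varphi_i^2$ over $I$ exceeds $\kappa^2/4$. This can happen for more than a proportion $\kappa$ of the intervals on at most $4L^2/\kappa^3$ levels.

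If the second condition fails on $I$, then $\kappa2^{-i-1}<D<(L+1/\kappa)2^{-i}$ on a subinterval of relative length $\kappa/(2L)$. These ranges of values are disjoint for different levels. So this can happen for more than a proportion $\kappa$ of the intervals on at most $2L/\kappa^2$ levels.
\end{proof}

We will use the following rescaling. Let $\sigma\in\cD$, and let $\zeta_0,\zeta$ be zeros of $G^+\circ\sigma$ with $|\zeta-\zeta_0|<r$. Suppose that $r\leq\rho_i/4<er$ at both points. Then
\[
\sigma^*(w)=f^i\circ\sigma(\zeta_0+4rw)
\]
belongs to $\cD$, and $\zeta$ corresponds to a point $w$ with $|w|<1/4$. For $\sigma^*$ we have $\rho_k^*(w)=\min(1-|w|,\rho_{i+k}(\zeta)/4r)$. Therefore
\begin{equation}\label{rescale}
g_k^*=g_{i+k}+\log r+O(1),\qquad D_k^*=D_{i+k}+O(1).
\end{equation}

\begin{lemma}\label{cover}
Given $\eta>0$, there are $\kappa>0$ and an integer $R$ such that the following holds for all large $n$ divisible by $2^R$ and all $\sigma\in\cD$. The set $E(\sigma)$ splits into at most $e^{\eta n}$ subsets, called types. Each type comes with a divisor $m\geq2^{-R}n$ of $n$ and integers $N_0\leq\dots\leq N_{n/m}$ such that
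\[
e^{-N_u}\leq\rho_{um}(\zeta)/4<e^{1-N_u}
\]
for all its points $\zeta$. With $\chi_u=(N_{u+1}-N_u)/m$, the type is covered by
\[
\exp\Big(m\sum_uH_\eta(\chi_u)+7\eta n\Big)
\]
discs of radius $e^{-N_{n/m}}$ centred at its points. Those of its points which satisfy $D_0\geq n/\kappa+2An$ are covered by $e^{7\eta n}$ such discs.
\end{lemma}
\begin{proof}
Take $\kappa$ as in Lemma \ref{window}, with $4A\kappa<\eta/2$. By \eqref{lip}, Lemma \ref{select} applies with $L=2A$ to the functions $t\mapsto g_{tn}/n$ and $t\mapsto D_{tn}/n$, interpolated linearly. For each $\zeta$ it gives a level $i$, hence $m=2^{-i}n$, and a set of exceptional intervals. The type of $\zeta$ records these data and the integers $N_u$. The number of types is bounded by a polynomial in $n$, and $\chi_u\in[0,A]$.

We cover a type by discs of radius $e^{-N_u}$ centred at its points, by induction on $u$. For $u=0$ a bounded number is enough. Given one such disc, rescale it as above. If the $u$th interval is not exceptional then, by \eqref{rescale}, the points of the type in this disc are shallow or deep for $\sigma^*$ and satisfy $|g_k^*-\chi_uk|\leq2\kappa m$. By Lemma \ref{window} they are covered by $O(e^{m(H_\eta(\chi_u)+6\eta)})$ discs of radius $e^{-N_{u+1}}$. If the interval is exceptional, $O(e^{2Am})$ discs are enough. Multiplying these bounds gives the first estimate.

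If $D_0\geq n/\kappa+2An$, then $D_k\geq n/\kappa$ for all $k\leq n$. Such a point is deep in every interval, and the bound for deep points gives the second estimate.
\end{proof}

\section{Proof of Theorem \ref{main}}

We begin with the upper bounds on a curve. Near any point of $\supp\nu_\gamma$, a small piece of $\gamma$ is mapped by an iterate of $f$ to a disc $\sigma\in\cD$. This does not change local dimensions. So it is enough to consider subsets of $E(\sigma)$.

Let $c>0$ and consider the points with $\limsup g_k/k>c$. By \eqref{lip}, they satisfy $g_n\geq cn$ for infinitely many $n$ divisible by $2^R$. We have $H_\eta(\chi)\leq\delta\chi+2\eta$. So in Lemma \ref{cover}, a type with $N=N_{n/m}\geq cn$ is covered by $e^{\delta N+9\eta n}$ discs of radius $e^{-N}$. For $\xi>0$, the sum of the $(\delta+\xi)$th powers of these radii, over all such types, is at most $e^{(10\eta-\xi c)n}$. This is summable in $n$ if $\eta$ is small. By Lemma \ref{scales},
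\begin{equation}\label{up1}
\dim(\supp\nu_\gamma\setminus X_\infty(\gamma))\leq\delta.
\end{equation}

Now let $\alpha<\infty$ and $\chi=(\log d)/\alpha$. If $g_k/k\to\chi$, then for all large $n$ the type of the point satisfies $|\chi_u-\chi|\leq\eta$ for every $u$. These types are covered by $e^{n(H_{2\eta}(\chi)+8\eta)}$ discs of radius at most $e^{-n(\chi-\eta)}$. Letting $\eta\to0$, we obtain
\begin{equation}\label{up2}
\dim X_\alpha(\gamma)\leq F(\alpha),
\end{equation}
where the right hand side is read as $0$ if $\alpha\notin[\alpha_{\min},\alpha_{\max}]$.

To pass to $\C^2$ we compare balls with lines. For $x\in J^+$ and $v\neq0$, let $r_k(x,v)$ be the largest $r$ such that $G^+(x+tv)<d^{-k}$ whenever $|t|<r$.

\begin{lemma}\label{lines}
For every $x\in J^+$ and almost every unit vector $v$,
\[
\log r_k(x,v)=\log R_k(x)+o(k).
\]
\end{lemma}
\begin{proof}
The set $\{v:\max_{|t|\leq1}G^+(x+tv)<d^{-k}\}$ is a balanced pseudoconvex domain with Minkowski functional $1/r_k(x,\cdot)$. The logarithm of such a functional is plurisubharmonic, see \cite{JP}. Thus $u_k(v)=\log(R_k(x)/r_k(x,v))$ is plurisubharmonic, satisfies $u_k(tv)=u_k(v)+\log|t|$, and has maximum $0$ on the unit sphere. Functions with these properties form a bounded set in $L^2$ of the sphere. So the set of unit vectors with $u_k<-\varepsilon k$ has measure $O((\varepsilon k)^{-2})$, and the Borel--Cantelli lemma applies.
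\end{proof}

Let $X$ be one of the Borel sets $X_\alpha$, with $\alpha<\infty$, or $J^+\setminus X_\infty$. Suppose that $2<s<\dim X$, and let $\mathfrak m$ be a probability measure of finite $s$-energy with compact support in $X$. Let $\pi_v$ be the orthogonal projection along $\C v$. The set of unit vectors $v$ with $|\pi_v(z)|<r$ has measure $O(r^2/|z|^2)$. By Fatou's lemma,
\[
\liminf_{r\to0}r^{-2}\int_{|\pi_v(y-x)|<r}|x-y|^{2-s}\,d\mathfrak m(y)
\]
is integrable in $(x,v)$. As in the Marstrand--Mattila slicing theorem \cite[Chapters 9 and 10]{Ma}, it follows that for almost every $v$ the projection of $\mathfrak m$ is absolutely continuous, and almost every conditional measure on a line parallel to $v$ has finite $(s-2)$-potential almost everywhere.

By Fubini's theorem we can choose $v$ and such a line so that Lemma \ref{lines} holds at almost every point for the conditional measure. These points form a set of dimension at least $s-2$. By Lemma \ref{scales}, they have local dimension $\alpha$ for the slice, respectively they do not have infinite local dimension. So \eqref{up1} and \eqref{up2} give all the upper bounds in parts 1, 2 and 3.

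We turn to the lower bounds. Choose holomorphic coordinates identifying a small neighbourhood of $p$ with $\D\times\D$, so that the local unstable and stable manifolds are the horizontal and vertical axes. Let $\cW$ be the family of holomorphic graphs $u\mapsto(u,\varphi(u))$ over $\D$ in this bidisc.

\begin{lemma}\label{block}
Let $\mu\in\M$ and $\varepsilon>0$. For all large $n$ and every $\sigma\in\cW$, there are $\lceil e^{n(h(\mu)-\varepsilon)}\rceil$ univalent maps $\theta:\D\to B(0,1/2)$ with disjoint images such that
\[
f^n\circ\sigma\circ\theta\in\cW\qquad\text{and}\qquad\big|\log|\theta'|+n\lambda(\mu)\big|\leq\varepsilon n\ \text{ on }\D.
\]
\end{lemma}
\begin{proof}
By (C), there is a horseshoe $\Lambda\ni p$ carrying an ergodic measure whose entropy and exponent are within $\varepsilon/4$ of those of $\mu$. As $\Lambda$ contains a fixed point, it is mixing and has the specification property. Fix a small $r>0$ and then a large $k$. For large $n$, specification applied to typical orbit segments of this measure gives the required number of points $y\in\Lambda\cap W^u_{\rm loc}(p)$ with the following properties. First, $f^n(y)\in W^s_{\rm loc}(p)$, and the first and last $k$ points of the segment are $r$-close to $p$. Second, any two segments are $r$-separated at some time in $[k,n-k]$. Third, $\log\|Df^n|E^u_y\|$ is within $\varepsilon n/2$ of $n\lambda(\mu)$.

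Apply the graph transform to $\sigma$ along such a segment. The first $k$ steps bring the disc close to $W^u_{\rm loc}(p)$. The middle steps keep a small disc around the orbit close to the local unstable manifolds of $\Lambda$. The last $k$ steps stretch this disc across the bidisc. This defines $\theta$, with distortion bounded independently of $n$. Up to time $n-k$, the images of $\sigma(\theta(\D))$ stay within $r/3$ of the orbit of $y$. Hence the sets $\theta(\D)$ are disjoint.
\end{proof}

\begin{lemma}\label{lower}
Let $\mu_i\in\M$ satisfy $\lambda(\mu_i)\to\chi\geq0$ and $h(\mu_i)/\lambda(\mu_i)\to s$. If $\gamma$ meets $W^s(p)$ transversely, then $\supp\nu_\gamma$ contains a non-empty set of dimension at least $s$ on which $\psi_k/k\to\chi$.
\end{lemma}
\begin{proof}
By the inclination lemma we may assume that $\gamma\in\cW$. Write $\lambda_i=\lambda(\mu_i)$, and let $n_i$ be given by Lemma \ref{block} for $\mu_i$ and $\varepsilon=\lambda_i/i$, with $n_i\lambda_i\geq1$. We build nested families of topological discs by applying that lemma $M_1$ times with $(\mu_1,n_1)$, then $M_2$ times with $(\mu_2,n_2)$, and so on. Let $\tau_t$ and $L_t$ be the sums of $n_i$ and of $n_i\lambda_i$ over the first $t$ generations. If $M_i$ grows fast enough, then
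\[
\tau_{t+1}/\tau_t\to1,\qquad L_{t+1}/L_t\to1,\qquad L_t/\tau_t\to\chi.
\]

There are at least $e^{(s-o(1))L_t}$ discs of generation $t$, and they are disjoint. Each is the image of $\D$ under a univalent map whose derivative has modulus $e^{-(1+o(1))L_t}$ everywhere. By Koebe's theorem, both its inner radius and its diameter are $e^{-(1+o(1))L_t}$. Comparing areas, a round disc of radius $e^{-L_t}$ meets at most $e^{o(L_t)}$ of them. The measure which gives equal mass to all discs of each generation therefore has lower local dimension at least $s$ everywhere. So the limit set has dimension at least $s$.

The points of the limit set have bounded forward orbits. They satisfy $\psi_{\tau_t}=(1+o(1))L_t$, and hence $\psi_k/k\to\chi$. Finally, on a member of $\cW$ the function $G^+$ vanishes at $u=0$. It does not vanish identically, by \eqref{cauchy} and the expansion transverse to $W^s(p)$. So every disc of the construction has positive $\nu_\gamma$-measure, and the limit set lies in $\supp\nu_\gamma$.
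\end{proof}

By (B), Lemma \ref{lower} applies whenever $\nu_\gamma\neq0$. The number $\chi$ in that lemma is a limit of exponents of measures in $\M$, so $\chi'\leq0$. By Lemmas \ref{lyap} and \ref{scales}, the points constructed belong to $X_\alpha(\gamma)$ and their images belong to $X_\alpha$, where $\alpha=(\log d)/\chi$. Thus $\dim X_\alpha(\gamma)\geq s$.

The lemma also applies to every line in an open family of parallel complex lines transverse to $W^s_{\rm loc}(p)$. Each of them meets $X_\alpha$ in a non-empty set of dimension at least $s$. By \cite[Theorem 7.7]{Ma}, $\dim X_\alpha\geq2+s$.

Taking $(\lambda(\mu_i),h(\mu_i))\to(\chi,H(\chi))$ completes the proof of part 1. Since $\sup F=\delta$, part 3 follows as well.

Suppose finally that $\alpha_{\max}=\infty$. Then $(0,0)\in\cS$, because $h\leq2\lambda$. By convexity $H(\chi)/\chi$ is nonincreasing, so $F$ is nondecreasing. Convexity also gives measures $\mu_i\in\M$ with $\lambda(\mu_i)\to0$ and $h(\mu_i)/\lambda(\mu_i)\to\delta$. Hence $\dim X_\infty(\gamma)\geq\delta$ and $\dim X_\infty\geq2+\delta$. Together with part 3 this proves part 4.

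\section{Proof of Theorems \ref{horse} and \ref{legendre}}

Let $\chi\in(\chi_{\inf},\chi_{\sup})$ and $\varepsilon>0$. Choose a horseshoe $\Lambda$ which carries measures with exponents on both sides of $\chi$, and a measure for which $(\lambda,h)$ is very close to $(\chi,H(\chi))$. A convex combination of these has exponent exactly $\chi$ and entropy at least $H(\chi)-\varepsilon$. The number $\chi$ is interior to the range of exponents on $\Lambda$. So among the measures on $\Lambda$ with exponent $\chi$, the entropy is maximised by the equilibrium state of $-t\log\|Df|E^u\|$ for some $t$. This measure is ergodic. The opposite inequality holds by the definition of $H$, and Theorem \ref{horse} follows.

The projective map $(\chi,h)\mapsto((\log d)/\chi,h/\chi)$ takes $\cS\cap\{\chi>0\}$ to a closed convex set whose upper boundary is the graph of $F$. So $F$ is concave and upper semicontinuous, and hence continuous on its interval of definition. Moreover $\beta(q)=\sup_\alpha\{F(\alpha)-q\alpha\}$. The Fenchel--Moreau theorem gives part 1 of Theorem \ref{legendre}. In the same way, $H(\chi)=\inf_t\{P(t)+t\chi\}$.

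For part 2, let $x\in K^+$ satisfy $\frac1n\log\|Df^n(x)\|\to\chi>0$. Then $\chi\geq\chi'$, since $\|Df^n\|^2\geq|b|^n$. By the Borel--Cantelli lemma, $\frac1n\log|Df^n(x)v|\to\chi$ for almost every $v$. Lemmas \ref{lyap} and \ref{scales} show that $x\in X_\alpha$, where $\alpha=(\log d)/\chi$. So the upper bound follows from Theorem \ref{main}. For the lower bound, Lemma \ref{lyap} shows that the points constructed in Lemma \ref{lower} lie in the level set, and we conclude with parallel lines as before.

\section{Proof of Theorem \ref{equil}}

Fix $t\in[0,\delta)$, so that $P=P(t)>0$. The first step is to show that a measure of almost maximal free energy rarely sees a large drop in the unstable derivative.

\begin{lemma}\label{tight}
There is a constant $C$ such that for every $\eta>0$ there is $\Delta>0$ with the following property. For all $\mu\in\M$ and $i\geq1$,
\[
h(\mu)-t\lambda(\mu)\leq(1-\vartheta)P+C\eta,\qquad\text{where }\vartheta=\mu\{\log\|Df^i|E^u\|<-\Delta\}.
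\]
\end{lemma}
\begin{proof}
Fix a large $n$ as in Lemma \ref{cover}. We have $H_\eta(\chi)\leq P+t(\chi+\eta)$ and $t\leq2$. So for every $\sigma\in\cD$, the radii $r$ of the discs given by that lemma, taken over all types, satisfy $\sum r^t\leq e^{n(P+10\eta)}$. For the points with $D_0\geq n/\kappa+2An$ we get a cover with $\sum r^t\leq e^{8\eta n}$.

Let $\sigma\in\cD$ be a small disc centred at a typical point of $\mu$ in its unstable manifold. Let $Y\subset E(\sigma)$ be the set of parameters of typical points. By \cite{LY}, $\dim Y\geq h(\mu)/\lambda(\mu)$. By Lemma \ref{lyap}, $g_k/k\to\lambda(\mu)$ on $Y$.

For a point of $Y$, the times $k$ with $\psi_k-\psi_{k-i}<-\Delta$ have density $\vartheta$. At such a time $D_k\geq D_{k-i}+\Delta\geq\Delta-A$, since $g_k$ is nondecreasing. Divide the times into blocks of length $n$. Choose $\Delta$, depending only on $\eta$, so large that the second of the two bounds above applies, after rescaling, to every block containing such a time. This is possible by \eqref{lip} and \eqref{rescale}. For each point of $Y$ and all large $N$, the second bound then applies to at least $(\vartheta-\eta)N$ of the first $N$ blocks.

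Apply Lemma \ref{cover} to $N$ successive blocks, rescaling after each one. Sum over the at most $2^N$ choices of the blocks in which the second bound is used. We obtain a family of discs with
\[
\sum r^t\leq\exp\big(Nn((1-\vartheta+\eta)P+11\eta)\big).
\]
For large $N$, each point of $Y$ lies in one of them whose radius is comparable to $e^{-g_{Nn}}=e^{-Nn(\lambda(\mu)+o(1))}$. Therefore
\[
\lambda(\mu)\dim Y\leq(1-\vartheta+\eta)P+11\eta+t\lambda(\mu).
\]
As $P\leq\log d$, the lemma follows.
\end{proof}

Let $(\chi,h)\in\cS$ satisfy $h-t\chi=P$, and choose $\mu_n\in\M$ with $(\lambda(\mu_n),h(\mu_n))\to(\chi,h)$. Lift $\mu_n$ to $\Omega_0\times\mathbb P^1$ using the unstable direction, and let $\hat\mu$ be a limit of these lifts. The function $\psi(x,L)=\log\|Df(x)|L\|$ is continuous, so $\int\psi\,d\hat\mu=\chi$. Entropy is upper semicontinuous for $C^\infty$ maps \cite{N}, so the projection of $\hat\mu$ to $\Omega_0$ has entropy at least $h$.

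By Lemma \ref{tight}, the open set where the $i$th Birkhoff sum of $\psi$ is less than $-\Delta$ has $\hat\mu$-measure at most $C\eta/P$, for every $i$. Letting $i\to\infty$ and then $\eta\to0$, we see that $\int\psi\geq0$ for almost every ergodic component of $\hat\mu$.

Consider such a component, with projection $\mu$. Its integral of $\psi$ is one of the exponents of $\mu$. If $h(\mu)=0$, then $h(\mu)-t\int\psi\leq0<P$. Otherwise $\mu\in\M$ and $\int\psi=\lambda(\mu)$, so $h(\mu)-t\int\psi\leq P$. The average of these quantities over the components is at least $h-t\chi=P$. Hence almost every component projects to an equilibrium state in $\M$, and $\chi$ is the average of their exponents. In particular, equilibrium states exist.

For uniqueness we use a theorem of Buzzi, Crovisier and Sarig \cite[Section 1.6]{BCS1}. It applies to a smooth diffeomorphism of a closed manifold of any dimension, and to the sum of a H\"older function and $-t\log\|Df|E^u\|$. It states that at most one ergodic hyperbolic equilibrium state is homoclinically related to a given saddle. We need to place $\Omega_0$ in a closed manifold without creating competing measures.

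Let $B$ be a closed ball containing $\Omega_0$ in its interior, and extend $f|B$ to a diffeomorphism $\tilde f$ of $S^4$. On the circle $\R/5\Z$ take two orientation preserving diffeomorphisms $\phi_0$ and $\phi_1$. The fixed points of $\phi_0$ are hyperbolic sinks at $0,2$ and sources at $1,7/2$. The map $\phi_1$ sends $[-1,3]$ into $(1,3)$. Let $s:S^4\to[0,1]$ be smooth, equal to $0$ near $\Omega_0$ and to $1$ outside $B$. Using the natural lifts of $\phi_0$ and $\phi_1$, put
\[
\hat f(x,y)=\big(\tilde f(x),(1-s(x))\phi_0(y)+s(x)\phi_1(y)\big).
\]

The sets $S^4\times[-1,3]$ and $S^4\times[1,3]$ are forward invariant. An ergodic measure which charges $S^4\times[-1,1)$ is therefore carried by this set. It must then be carried by $B\times[-1,1)$, and hence by $\Omega_0\times\{0\}$. All other ergodic measures are carried by $\{y\notin(-1,1)\}$.

Subtract from $-t\log\|D\hat f|E^u\|$ a smooth function of $y$ which vanishes at $0$ and is very large outside $(-1,1)$. Ergodic measures on $\Omega_0$ which are not in $\M$ have zero entropy and free energy at most $0<P$. So the ergodic equilibrium states of the new potential are exactly the equilibrium states in $\M$, placed on $\Omega_0\times\{0\}$. Each of them is homoclinically related to a saddle orbit \cite{K}, and hence to $(p,0)$. Thus there is only one, which we call $\mu_t$. If $f$ was replaced by an iterate, uniqueness shows that $\mu_t$ is also invariant under the original map.

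We have shown that $(\lambda(\mu_t),h(\mu_t))$ is the only point of $\cS$ at which $h-t\chi=P(t)$. Hence the convex function $P$ is differentiable at $t$, with derivative $-\lambda(\mu_t)$, and so it is $C^1$ on $[0,\delta)$. This point lies on the graph of $H$, which gives the formula for $F$.

\end{document}
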